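\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CN}{\mathbb{C}^N}
\newcommand{\dbar}{\bar\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\Tm}{\mathfrak{T}}
\DeclareMathOperator{\imag}{Im}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{cl}{Claim}
\begin{document}
\title[$C^\infty$-regularity for H\"older CR homeomorphisms]{A $C^\infty$-regularity theorem for H\"older CR homeomorphisms of essentially finite hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a CR homeomorphism between smooth, essentially finite hypersurfaces in $\CN$ is smooth as soon as it and its inverse are H\"older continuous, with any positive exponent. The hypersurfaces need not be pseudoconvex and may be foliated by complex curves. In particular, the result holds for $k$-nondegenerate hypersurfaces, whatever the value of $k$. In arbitrary codimension we show that every $C^1$ CR diffeomorphism between smooth, minimal, essentially finite generic submanifolds is smooth.
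\end{abstract}
\maketitle

\section{Introduction and statement of results}

Let $M\subset\CN$ be a smooth generic submanifold of real codimension $d$, with $n=N-d\geq1$. Near any of its points, which we move to $0$, there are linear coordinates $Z=(z,w)\in\C^n\times\C^d$ in which $M$ has a defining function
\begin{equation}\label{E:rho}
\rho=\imag w-\varphi(z,\real w),\qquad \varphi(0)=0,\quad d\varphi(0)=0 .
\end{equation}
Let $\phi_0$ be a smooth $\C^d$-valued function which equals $\bar w$ on $M$ and whose derivatives $\partial\phi_0/\partial\bar w_j$ vanish to infinite order on $M$. Put $\phi_\alpha=\partial_{\bar z}^\alpha\phi_0$. If $L_1,\dots,L_n$ are the CR vector fields on $M$ with $L_j\bar z_k=\delta_{jk}$, then $\phi_\alpha=L^\alpha\bar w$ on $M$. Objects attached to a second submanifold $M'$ will carry a prime.

The following notion is due to Baouendi, Jacobowitz and Treves \cite{BJT} for real-analytic submanifolds. For the smooth case, and for its independence of the coordinates, see \cite{DA} and \cite{BER}.

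\begin{defin}\label{D:ess}
Let $I\subset\C[[Z]]$ be the ideal generated by the components of the series
$\sum_{|\beta|\geq1}\partial_Z^\beta\phi_\alpha(0)Z^\beta/\beta!$, $\alpha\in\mathbb N^n$.
Then $M$ is \emph{essentially finite} at $0$ if $I$ has finite codimension. It is \emph{$k$-nondegenerate} at $0$ if $k$ is the least integer such that the series with $|\alpha|\leq k$ generate the maximal ideal.
\end{defin}

When no point is named, a condition is required at every point. Hypersurfaces of finite D'Angelo type are essentially finite. So are many hypersurfaces foliated by complex curves, such as the tube over the light cone. By a \emph{CR homeomorphism} we mean a homeomorphism $H$ such that the components of $H$ and of $H^{-1}$ are CR functions in the sense of distributions. Our main result is the following.

\begin{thm}\label{T:main}
Let $M,M'\subset\CN$ be smooth, essentially finite real hypersurfaces, and let $H\colon M\to M'$ be a CR homeomorphism. If $H$ and $H^{-1}$ are locally H\"older continuous with some positive exponent, then $H$ is a smooth diffeomorphism.
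\end{thm}

Lamel \cite{La} proved that a CR diffeomorphism of class $C^k$ between minimal $k$-nondegenerate submanifolds is smooth. For hypersurfaces, Theorem~\ref{T:main} shows that no derivative at all is needed, however large $k$ is. Smooth CR diffeomorphisms of minimal, essentially finite real-analytic submanifolds are real-analytic (\cite{BJT}, \cite{Tu1}), so we also obtain a reflection principle.

\begin{cor}
If $M$ and $M'$ in Theorem~\ref{T:main} are real-analytic, then $H$ extends biholomorphically to a neighbourhood of each point of $M$.
\end{cor}

In higher codimension one derivative is enough. The next theorem is the $C^\infty$ counterpart of the theorem of \cite{BJT}.

\begin{thm}\label{T:codim}
Let $M,M'\subset\CN$ be smooth, essentially finite generic submanifolds of codimension $d$, with $M$ minimal. Then every CR diffeomorphism $H\colon M\to M'$ of class $C^1$ is smooth.
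\end{thm}

In neither theorem can essential finiteness be weakened to holomorphic nondegeneracy. Consider, near $0\in\C^3$,
\[
M\colon \imag w=|z_1|^2+|wz_2+z_1^m|^2,\qquad M'\colon \imag w=|z_1|^2+|wz_2|^2 .
\]
Both are minimal, and Levi-nondegenerate at generic points. On both we have $|z_1|^2\leq|w|$. Hence $H=(z_1,z_2+z_1^m/w,w)$ is a CR diffeomorphism of class $C^k$ if $m>2k+2$. It is not smooth, as one sees on the surface $z_2=\real w=0$.

The history of the problem begins with Fefferman's theorem \cite{Fe} and its proofs by reflection, due to Nirenberg, Webster and Yang \cite{NWY} and to Pinchuk and Khasanov \cite{PK}. Bell \cite{Be} and Bell and Catlin \cite{BC} proved smoothness of CR homeomorphisms between pseudoconvex hypersurfaces of finite type. Their method rests on subelliptic estimates, which fail in the presence of complex curves. Tumanov \cite{Tu2} treated H\"older CR homeomorphisms of strictly pseudoconvex submanifolds of higher codimension with generating Levi form. For Lipschitz maps see Balakumar and Verma \cite{BV}. The method of \cite{La} was developed further by Berhanu and Xiao \cite{BX} and by Lamel and Mir \cite{LM}; it requires as many derivatives of the map as occur in the nondegeneracy condition. For the real-analytic theory see Diederich and Pinchuk \cite{DP}, Merker \cite{Me}, and the survey \cite{PSS}. We do not know whether the H\"older condition in Theorem~\ref{T:main} can be dropped, or whether that theorem holds in higher codimension.

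Our aim in both proofs is to show that all the functions $\phi'_\alpha\circ H$ extend almost holomorphically to the side opposite to the one where $H$ extends. These \emph{reflection identities} come from the real-analytic theory. For $|\alpha|=1$ they amount to the lift to complex tangent spaces used in \cite{NWY}. To establish them for a map without derivatives, we push coordinate vector fields forward by $H$ and study them on the target. We use deformations of analytic discs, in the tradition of \cite{Tr} and \cite{Tu1}, to prove versions of the lemmas of Hopf and Julia which need no pseudoconvexity. These show that the rough part of a pushed-forward field has long complex trajectories, and along these trajectories the nonlinear terms can be absorbed.

Sections~\ref{S:wedges} and~\ref{S:fields} contain the tools. In section~\ref{S:boot} we show that the reflection identities imply smoothness, and we prove Theorem~\ref{T:codim}. Section~\ref{S:normal} deals with the normal derivative of a H\"older CR homeomorphism, and Theorem~\ref{T:main} is proved in section~\ref{S:proof}.

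\section{Boundary values on wedges}\label{S:wedges}

Fix a unit vector $t_0\in\R^d$, with $t_0=1$ if $d=1$, and put $e=(0,t_0)\in\CN$. A \emph{wedge} will be a set $\{Z\text{ near }0\colon\rho(Z)\in\Gamma\}$, where $\Gamma\subset\R^d\setminus\{0\}$ is an open convex cone containing $t_0$. We write $\delta=|\rho|$, and note that $\rho(Z+iye)=\rho(Z)+yt_0$ for real $y$. Each estimate is asserted on some wedge, which may shrink from one step to the next. We write $\partial_v$ for the holomorphic derivative in the direction $v\in\CN$, and $\Delta$ for a Laplacian in one complex variable. We shall often use the interpolation inequality
\begin{equation}\label{E:interp}
\|g\|_{C^j}\leq C\|g\|_{C^0}^{1-j/l}\|g\|_{C^l}^{j/l},\qquad 0\leq j\leq l,
\end{equation}
on a fixed bounded convex domain.

For $\mu\in\R$, let $\Lambda^\mu$ be the class of holomorphic functions on a wedge with
\[
|D^lf|\leq C_l(1+\delta^{\mu-l})\qquad\text{for all }l\geq0 .
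\]
If $\mu>0$ is not an integer, such a function is of class $C^\mu$ up to $M$. We need two elementary facts.

\begin{lem}\label{L:classes}
\emph{(a)} Let $f$ be holomorphic on a wedge. If $\partial_e^mf=O(\delta^{\mu-m})$, where $m>\mu$ and $\mu\notin\mathbb Z$, then $f\in\Lambda^\mu$.

\emph{(b)} Let $f\in\Lambda^\mu$, and let $K$ map a wedge with edge $M'$ holomorphically into the wedge where the estimates for $f$ hold, with $\delta\circ K$ comparable to $\delta'$. If $\mu<0$, or if $K\in\Lambda^{\max(1,\mu)}$, then $f\circ K\in\Lambda^\mu$.
\end{lem}

\begin{proof}
In (a), the Cauchy estimates give $\partial_e^mD^lf=O(\delta^{\mu-m-l})$, and we integrate $m$ times along the rays $Z+iye$. Part (b) follows from the Cauchy estimates if $\mu<0$, and from the chain rule otherwise.
\end{proof}

We use almost holomorphic extensions as in \cite{La}. Put $\dbar_j=\frac12(\partial_{s_j}+i\partial_{t_j})$. Extend the parametrization $(z,s)\mapsto(z,s+i\varphi(z,s))$ of $M$ to a local diffeomorphism $\Psi(z,s,t)$ whose first component is $z$ and for which $\dbar_j\Psi$ vanishes to infinite order on $t=0$. Since $\rho\circ\Psi=t+o(|t|)$, wedges may equally be described by conditions $t\in\Gamma$.

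Let $\A^\pm$ be the class of functions $F(z,s,t)$ which, for some cone $\Gamma$ as above, have the following properties near $0$:
\begin{itemize}
\item $F$ is continuous for $t\in\pm\Gamma\cup\{0\}$ and smooth for $t\in\pm\Gamma$;
\item each derivative of $F$ is $O(|t|^{-l})$ for some $l$;
\item each derivative of $\dbar_jF$ is $O(|t|^l)$ for every $l$.
\end{itemize}
A function on $M$ is said to be in $\A^\pm$ if it is the boundary value of such an $F$. These classes are algebras. They contain the smooth functions on $M$, and they contain $1/F$ along with $F$ if $F(0)\neq0$. The map $F\mapsto\overline{F(z,s,-t)}$ interchanges them. If $f$ is holomorphic on a wedge and continuous up to $M$, then $f\circ\Psi\in\A^+$.

Multiplying by a cutoff function whose $\dbar_j$-derivatives are flat on $t=0$, we may always assume that $F$ has small compact support. The next lemma is a variant of a theorem of Rosay \cite{Ro}.

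\begin{lem}\label{L:C1}
If the boundary value of $F\in\A^\pm$ is of class $C^1$, then the first derivatives of $F$ in $(z,s)$ belong to $\A^\pm$. Their boundary values are the derivatives of the boundary value of $F$.
\end{lem}

\begin{proof}
Apply the maximum principle on the half-planes $s+it=s_0+\zeta t'$, where $\imag\zeta>0$ and $t'\in\pm\Gamma$ is a unit vector. For functions with support in a fixed bounded set it gives
\[
\sup|F|\leq\sup_{t=0}|F|+C\sum_j\sup|\nabla\dbar_jF| .
\]
Applied to the difference of two difference quotients of $F$ in $(z,s)$, this inequality shows that the difference quotients converge uniformly.
\end{proof}

We also need a quantitative edge-of-the-wedge theorem.

\begin{lem}\label{L:edge}
Let $F\in\A^+$, $G\in\A^-$ and $|\beta|\geq1$. For small $r>0$ we have, on some wedge,
\[
|\partial_s^\beta F(z,s,t)|\leq C+C\int_{|x|\leq r}\frac{|F(z,s+x,0)-G(z,s+x,0)|}{(|t|+|x|)^{d+|\beta|}}\,dx .
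\]
The wedge and $C$ can be kept fixed when $F$ and $G$ range over bounded subsets of finite-dimensional spaces.
\end{lem}

\begin{proof}
Cut off $F$ and $G$ by the same function, and take Fourier transforms in $s$. Both transforms satisfy equations of the form
\[
\partial_{t_j}\bigl(e^{t\cdot\xi}\hat F\bigr)=e^{t\cdot\xi}r_j ,
\]
where $r_j$ is rapidly decreasing in $\xi$, uniformly in $(z,t)$. Let $\Gamma^*$ be the closed dual cone of $\Gamma$. We integrate these equations in three ways.

If $t\cdot\xi\geq0$, integration from $0$ to $t$ shows that $\hat F(\xi,t)-e^{-t\cdot\xi}\hat F(\xi,0)$ is rapidly decreasing. If $\xi\notin\Gamma^*$, we choose $t'\in\Gamma$ with $t'\cdot\xi<0$ and integrate along the ray $t+\R_+t'$; this shows that $\hat F(\xi,t)$ is rapidly decreasing. Finally, integration along $-\R_+t_0$ shows that $\hat G(\xi,0)$ is rapidly decreasing where $t_0\cdot\xi\geq0$.

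Choose $\omega(\xi)$ homogeneous of degree $0$ and smooth off the origin, equal to $1$ on $\Gamma^*$, and supported where $t_0\cdot\xi\geq c|\xi|$. For $t$ in a narrow cone around $t_0$, let $k_t$ have Fourier transform $\omega(\xi)(i\xi)^\beta e^{-t\cdot\xi}$. The three statements above give
\[
\partial_s^\beta F(z,\cdot,t)=k_t*(F-G)(z,\cdot,0)+O(1),
\]
with a remainder that is linear in $(F,G)$. Since $|\partial_\xi^{\beta'}\hat k_t|\leq C|\xi|^{|\beta|-|\beta'|}e^{-c|t||\xi|}$ for all $\beta'$, a dyadic decomposition gives $|k_t(x)|\leq C(|t|+|x|)^{-d-|\beta|}$.
\end{proof}

\section{An estimate for holomorphic vector fields}\label{S:fields}

In this section $M$ is essentially finite at $0$. Choose $k$ so that the series in Definition~\ref{D:ess} with $|\alpha|\leq k$ generate $I$, and put $\phi=(\phi_\alpha)_{|\alpha|\leq k}$. The unit disc is denoted by $\mathbb D$.

\begin{lem}\label{L:discs}
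There are a bounded neighbourhood $U$ of $0$ and constants $C$ and $\kappa\in(0,1)$ such that every holomorphic map $\gamma\colon\mathbb D\to U$ satisfies
\[
|\gamma'(0)|\leq C\sup_{\mathbb D}|\partial_\zeta(\phi\circ\gamma)|^\kappa .
\]
\end{lem}

\begin{proof}
Let $m$ be the codimension of $I$. Put $S=\sum_{j=1}^m|\partial_\zeta^j(\phi\circ\gamma)(0)|^2$. This is a real polynomial in the $m$-jet of $\gamma$ and in the array
\[
c=\bigl(\partial_Z^\beta\phi(\gamma(0))\bigr)_{1\leq|\beta|\leq m}.
\]
Let $I_c$ be the ideal generated by the components of $\sum c_\beta Z^\beta/\beta!$ and by all monomials of degree $m+1$. Its codimension is upper semicontinuous in $c$. It is therefore at most $m$ on a closed ball $B$ around the array belonging to $\gamma(0)=0$.

If $S=0$ and $\gamma'(0)\neq0$, then composition with $\gamma-\gamma(0)$ maps $\C[[Z]]/I_c$ onto $\C[\zeta]/(\zeta^{m+1})$. This is impossible for $c\in B$. Hence $\gamma'(0)$ vanishes wherever $S$ does. \L ojasiewicz's inequality \cite{BM}, on the product of $B$ and a closed ball of jets, gives $|\gamma'(0)|\leq CS^\kappa$ for some $\kappa\in(0,1)$.

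All derivatives of $\phi\circ\gamma$ are bounded on $\frac12\mathbb D$, uniformly in $\gamma$. So \eqref{E:interp} gives $S\leq C\sup|\partial_\zeta(\phi\circ\gamma)|$.
\end{proof}

We may decrease $\kappa$, and we take it to be irrational. The next lemma is our substitute for a subelliptic estimate. The point is that the loss $1-\kappa$ is less than one.

\begin{lem}\label{L:fields}
Let $B(Z_0,r)\subset U$, and let $\sigma>0$ be small in terms of $r$. Let $V$ be a holomorphic vector field on
\[
G=\{Z\in B(Z_0,r)\colon|\rho(Z)-\rho(Z_0)|<\sigma\},
\]
and suppose that $|V\rho|+|V\phi|\leq\eta$ on $G$. Then $|V(Z_0)|\leq C\eta\sigma^{\kappa-1}$.
\end{lem}

\begin{proof}
Let $\gamma$ solve $\gamma'=V(\gamma)$, $\gamma(0)=Z_0$, and let $\{|\zeta|<R\}$ be the largest disc on which $\gamma$ exists with values in $G$. Put $R_0=\sigma/(4\eta)$ and suppose that $R\leq R_0$. Then $|\rho\circ\gamma-\rho(Z_0)|\leq\sigma/2$. Lemma~\ref{L:discs}, applied on the disc of radius $R-|\zeta|$ about $\zeta$, gives
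\[
|\gamma'(\zeta)|\leq C\eta^\kappa(R-|\zeta|)^{\kappa-1}.
\]
Therefore $|\gamma-Z_0|\leq C\sigma^\kappa<r/2$. Thus $\gamma$ stays in a compact subset of $G$ and continues to a larger disc, a contradiction. So $R>R_0$, and Lemma~\ref{L:discs} gives $R_0|V(Z_0)|\leq C(\eta R_0)^\kappa$.
\end{proof}

\section{From the reflection identities to smoothness}\label{S:boot}

Let $H\colon(M,0)\to(M',0)$ be a CR homeomorphism with inverse $K$. We consider two conditions.
\begin{itemize}
\item[(W)] $H$ and $K$ extend continuously to mutually inverse holomorphic maps on wedges. Each maps some wedge into any prescribed wedge, and $\delta'\circ H$ is comparable to $\delta$.
\item[(R)] $\phi'_\alpha\circ H|_M\in\A^-$ for every $\alpha$.
\end{itemize}

\begin{prop}\label{P:boot}
Assume \emph{(W)} and \emph{(R)}, and let $M'$ be essentially finite at $0$, with exponent $\kappa$ in Lemma~\ref{L:discs}. If $H,K\in\Lambda^\lambda$, where $\lambda>0$ and $\lambda,\lambda+\kappa\notin\mathbb Z$, then $H\in\Lambda^{\lambda+\kappa}$.
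\end{prop}

\begin{proof}
Fix $v\in\CN$ and an integer $m>\lambda+1$. Consider the holomorphic vector fields
\[
X=(\partial_vH)\circ K,\qquad V=\partial_e^mX
\]
on the target wedge. By Lemma~\ref{L:classes}(b), $X\in\Lambda^{\lambda-1}$. We shall show that for each $\alpha$
\begin{equation}\label{E:Vphi}
V\phi'_\alpha=O(\delta'^{\,\lambda-m}).
\end{equation}

Let $Z_0'$ lie in a small wedge, put $\sigma=\delta'(Z_0')$, and choose $p'=(z_0',w_0')\in M'$ with $|Z_0'-p'|=\sigma$. Put $Z_0=K(Z_0')$, $p=K(p')$ and $\nu=\min(\lambda,1)$. Then $|Z_0-p|\leq C\sigma^\nu$. Choose an integer $l$ with $\nu^2l>m+2$, and let
\[
P(Z')=\sum_{|\beta|\leq l}\partial_{Z'}^\beta\phi_\alpha'(p')\frac{(Z'-p')^\beta}{\beta!},\qquad \Theta=P\circ H .
\]
The Taylor series of $\phi'_\alpha$ at $p'$ does not involve $\bar w'$. Taylor's formula in $\bar z'$ therefore gives
\[
P(Z')=\sum_{|\beta|\leq l}\phi'_{\alpha+\beta}(Z')\frac{(\bar z_0'-\bar z')^\beta}{\beta!}+O(|Z'-p'|^{l+1}).
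\]
By (R), and since $\bar H\in\A^-$, it follows that
\[
\Theta=G+O(|Z-p|^{\nu l})\quad\text{on }M,\qquad G\in\A^- .
\]
As $Z_0'$ varies, $\Theta\circ\Psi$ and $G$ stay in bounded subsets of finite-dimensional subspaces of $\A^+$ and $\A^-$.

Apply Lemma~\ref{L:edge} at a point $Z=\Psi(z,s,t)$ with $|Z-p|\leq C\delta(Z)^\nu$. The numerator in the integral is $O((|t|+|x|)^{\nu^2l})$. Hence $\partial_s^\beta(\Theta\circ\Psi)$ is bounded at such points for $|\beta|\leq m+2$. By the chain rule the same holds for $\partial_w^\beta\Theta$, and in particular for $\partial_e^{m+2}\Theta$.

These points include the balls of radius $c(\sigma+y)$ about $Z_0+iye$, for $0\leq y\leq y_0$ with $y_0$ fixed. So $\partial_e^{m+2}D^j\Theta(Z_0+iye)=O((\sigma+y)^{-j})$. Integrating $m+2$ times in $y$, we get
\[
|D^j\Theta(Z_0)|\leq C,\qquad j\leq m+1,
\]
with $C$ independent of $Z_0'$.

Now $XP=(\partial_v\Theta)\circ K$ and $K\in\Lambda^\lambda$. The chain rule gives $\partial_e^m(XP)(Z_0')=O(\sigma^{\lambda-m})$. By the Leibniz rule, $\partial_e^m(XP)-VP$ involves only derivatives of $X$ of order less than $m$, which are $O(\sigma^{\lambda-m})$ as well. Finally,
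\[
(VP-V\phi'_\alpha)(Z_0')=O(\sigma|V(Z_0')|)=O(\sigma^{\lambda-m}).
\]
This proves \eqref{E:Vphi}.

The function $\phi_0'-\bar w'$ is the product of an invertible smooth matrix and $\rho'$. Hence $|V\rho'|\leq C|V\phi_0'|+C\delta'|V|=O(\delta'^{\,\lambda-m})$. We apply Lemma~\ref{L:fields} on $M'$, with a small multiple of $\delta'(Z_0')$ as the thickness of $G$. It gives $V=O(\delta'^{\,\lambda+\kappa-1-m})$, and so $X\in\Lambda^{\lambda+\kappa-1}$ by Lemma~\ref{L:classes}(a).

If $\lambda+\kappa>1$, this shows that $\partial_vH$ is bounded for every $v$, so that $H\in\Lambda^{\max(1,\lambda)}$. In either case Lemma~\ref{L:classes}(b) applies, and $\partial_vH=X\circ H\in\Lambda^{\lambda+\kappa-1}$.
\end{proof}

\begin{cor}\label{C:smooth}
Let $M$ and $M'$ be essentially finite at $0$. Assume that \emph{(W)} holds, that both $H$ and $K$ satisfy \emph{(R)}, and that $H,K\in\Lambda^\lambda$ for some $\lambda>0$. Then, for every $j$, both maps are of class $C^j$ near $0$.
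\end{cor}

\begin{proof}
Take $\lambda\in(0,1)$ rational, and a common irrational $\kappa$ for $M$ and $M'$. Apply Proposition~\ref{P:boot} repeatedly to both maps.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:codim}]
It suffices to verify the hypotheses of Corollary~\ref{C:smooth} at an arbitrary point, which we call $0$. By Tumanov's theorem \cite{Tu1}, continuous CR functions near a point of minimality extend continuously to holomorphic functions on a wedge. We choose $t_0$ accordingly. By Lemma~\ref{L:C1}, the extension of $H$ is $C^1$ up to $M$. Its complex Jacobian at $0$ is invertible, because its range contains $T_0M'$ and $M'$ is generic. After a linear change of the target coordinates, it is the identity.

On a closed convex subwedge, $H\circ\Psi$ differs from the identity by a map whose Lipschitz constant tends to $0$ at the origin. It therefore extends to a local homeomorphism of $\CN$ with the same property. This extension maps $t=0$ onto $M'$, and its composition with $\rho'$ is $t+o(|t|)$. Condition (W) follows, and $H,K\in\Lambda^1$.

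For (R) we differentiate along the CR vector fields of the target, as in the real-analytic theory. Write $H=(f,g)$. By Lemma~\ref{L:C1}, the matrix $(L_j\bar f_k)$ has entries in $\A^-$. It is invertible at $0$, so the entries $b_{kj}$ of its inverse are in $\A^-$ too. For a smooth function $\psi$ on $M'$ we have
\[
(L_k'\psi)\circ H=\sum_jb_{kj}L_j(\psi\circ H).
\]
Here $\psi\circ H$ is always of class $C^1$. By Lemma~\ref{L:C1}, $\psi\circ H\in\A^-$ thus implies $(L_k'\psi)\circ H\in\A^-$. Starting from $\phi_0'\circ H=\bar g$, we obtain (R) by induction. The same argument applies to $K$.
\end{proof}

\section{The normal derivative of a H\"older CR homeomorphism}\label{S:normal}

From now on $M$, $M'$ and $H$ are as in Theorem~\ref{T:main}, with $H(0)=0$ and $K=H^{-1}$. Let $\lambda\in(0,1)$ be a H\"older exponent for both maps.

Let $E$ be a small compact neighbourhood of $0$ in $M$, and put $E'=H(E)$. By the approximation theorem of Baouendi and Treves \cite{BT}, $H$ and $K$ are uniform limits of polynomial maps on $E$ and $E'$. They therefore extend continuously to the polynomial hulls $\hat E$ and $\hat E'$. By the maximum principle, the extensions are mutually inverse homeomorphisms between the hulls, and they are holomorphic between the interiors. If $0$ is an interior point of $\hat E$, then $H$ is biholomorphic near $0$. We assume that this is not the case.

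An essentially finite hypersurface contains no germ of a complex hypersurface. By Tr\'epreau's theorem (\cite{Tr}, see also \cite[Chapter 8]{BER}), all CR functions on the interior of $E$ extend holomorphically to a fixed side $D$ of $M$ near $0$. This side is then contained in $\hat E$. Since $H$ is injective on $\hat E$, it maps $D$ onto a side $D'$ of $M'$, in the sense of germs. We choose signs so that
\[
D=\{\rho>0\},\qquad D'=\{\rho'>0\}.
\]
The classical estimate for holomorphic functions with H\"older boundary values, applied on the lines $z=\mathrm{const}$, gives $\partial_wH=O(\rho^{\lambda-1})$. Thus $H\in\Lambda^\lambda$, and likewise $K\in\Lambda^\lambda$. The situation is symmetric in $H$ and $K$.

We write $F=O(\rho^{\mu-})$ if, for each $\eps>0$, we have $|F|\leq C\rho^{\mu-\eps}$ in some neighbourhood of $0$. Put $g=\rho'\circ H$. We begin with a Hopf lemma.

\begin{lem}\label{L:hopf}
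For $l=0,1,2$ we have $\nabla^lg=O(\rho^{1-l-})$. The same holds for $\rho\circ K$ on $D'$.
\end{lem}

\begin{proof}
Let $R(Z)=\dist(Z,\CN\setminus\hat E)$. Near $0$ we have $c\rho(Z)\leq R(Z)\leq|Z|$. Fix $q\in(1,2)$. We first show that
\begin{equation}\label{E:R}
R(Z)\geq c\,g(Z)^q\qquad\text{for }Z\in D\text{ near }0 .
\end{equation}
Choose $\vartheta$ with $\pi/(2q)<\vartheta<\pi/2$, and let
\[
\Sigma=\{\zeta\colon|\zeta|\leq r,\ |\arg(\zeta/i)|\leq\vartheta\}.
\]
Write $H(Z)=p'+iye$ with $p'\in M'$, so that $y=g(Z)$. If $r$ is small and $p'$ is near $0$, then $\gamma(\zeta)=K(p'+\zeta e)$ maps $\Sigma$ into $\bar D$. Its values lie in a neighbourhood of $0$ on which $|\partial\varphi/\partial s|\leq|\cos q\vartheta|$, where $s=\real w$. On the circular arc of $\partial\Sigma$ we have $\rho\circ\gamma\geq c_1>0$, uniformly in $p'$.

Put $b(\zeta)=-ic_2(\zeta/i)^q$, with $c_2>0$ small. On the two straight sides of $\Sigma$ we have $\imag b=|\cos q\vartheta|\,|b|$. Adding $be$ to $\gamma$ therefore does not decrease $\rho$ there. Consequently the disc
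\[
\gamma+(b-b(iy))e
\]
satisfies $\rho\geq c_2y^q$ on the whole of $\partial\Sigma$, and it passes through $Z$ at $\zeta=iy$. Its translates by vectors of length less than $cy^q$ still have their boundaries in $D\subset\hat E$, so they lie in $\hat E$. This proves \eqref{E:R}.

Now fix $Z$ and write $R=R(Z)$. The map $H$ is holomorphic and bounded on $B(Z,R)$. So all derivatives of $v\mapsto g(Z+Rv)$ are bounded for $|v|<1/2$, uniformly in $Z$. On the truncated cone $\{|v|<1/2,\ \imag v_N>|v|/2\}$ the point $Z+Rv$ lies in $D$, and $0<g\leq CR^{1/q}$ by \eqref{E:R}. Applying \eqref{E:interp} on this cone, we obtain for $l=1,2$ and any $\eps>0$
\[
|\nabla^lg(Z)|\leq CR^{1/q-\eps-l}\leq C\rho(Z)^{1/q-\eps-l}.
\]
Since $q$ can be taken arbitrarily close to $1$, this settles $l=1,2$. The case $l=0$ follows by integration, because $g=0$ on $M$.
\end{proof}

In particular, $\rho^{1+\eps}\leq g\leq\rho^{1-\eps}$ near $0$ for each $\eps>0$. Moreover, $g$ is H\"older continuous on $\bar D$ near $0$ with any given exponent less than $1$.

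Put $\tau=1+i\,\partial\varphi/\partial s$, so that $\partial_w\rho=\bar\tau/(2i)$. The real vector field $T=\tau\partial_w+\bar\tau\partial_{\bar w}$ annihilates $\rho$. If $H$ were smooth, $Tg$ would vanish on $M$. We now prove a quantitative form of this at the points where $K$ is not known to extend. The argument is in the spirit of Julia's lemma: a map which is close to the identity at large depth cannot push a point deeper, since otherwise the hull would be larger.

\begin{lem}\label{L:julia}
There is $\nu>0$ with the following property. If $p'\in M'$ is near $0$ and is not an interior point of $\hat E'$, then for small $y>0$
\[
|(Tg)(K(p'+iye))|\leq Cy^\nu ,
\]
uniformly in $p'$.
\end{lem}

\begin{proof}
Put $Z'=p'+iye$ and $Z=K(Z')$, so that $g(Z)=y$. Let $\theta=\lambda/13$ and
\[
\ell=y^{1-4\theta},\qquad \mu=y^{1+4\theta},\qquad x=\pm y^{1+\theta},\qquad \sigma=x\tau(Z)-i\mu .
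\]
Then $\ell^{1+\lambda}\leq y^{1+5\theta}=o(\mu)$. We use Lemma~\ref{L:hopf} with $\eps$ much smaller than $\theta$. Since $|\sigma|=o(\rho(Z))$, the point $Z_1=Z+\sigma e$ lies in $D$. Taylor's formula gives
\[
y_1:=g(Z_1)=y+x\,(Tg)(Z)+O(y^{1+3\theta/2})=y+o(y).
\]
We shall show that $y_1\leq y+C\mu$. Using both signs of $x$, we then get the lemma with $\nu=\theta/2$.

Put $e'=e/\overline{\tau'(p')}$. If $|Q-p'|=O(\ell^\lambda)$ and $|\zeta|=O(\ell)$, then
\begin{equation}\label{E:lin}
\rho'(Q+\zeta e')=\rho'(Q)+\imag\zeta+o(\mu).
\end{equation}
On $\Omega=\{|\zeta|\leq\ell,\ \imag\zeta\geq\mu\}$ define
\[
Q(\zeta)=H(Z_1)+(\zeta-iy_1)e' .
\]
By \eqref{E:lin}, $\rho'(Q(\zeta))=\imag\zeta+o(\mu)>0$. The point $K(Q(\zeta))$ lies within $O(\ell^\lambda)$ of $Z$. Hence
\[
\rho\bigl(K(Q(\zeta))-\sigma e\bigr)\geq\mu-C|x|\ell^\lambda>0 ,
\]
and we may define the holomorphic map
\[
\Phi(\zeta)=H\bigl(K(Q(\zeta))-\sigma e\bigr),\qquad\zeta\in\Omega .
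\]
It has values in $D'$, and $\Phi(iy_1)=Z'$. The H\"older continuity of $H$ and of $g$ gives
\[
|\Phi-p'|=O(\ell^\lambda),\qquad |\rho'\circ\Phi-\rho'\circ Q|\leq C|\sigma|^{1-\eps}\leq y .
\]

Let $b(\zeta)=3\zeta/\ell+i\zeta^2/\ell^2$. Then $\imag b\geq0$ on $\Omega$. On the circular arc $\zeta=\ell e^{i\vartheta}$ we have $\imag b=3\sin\vartheta+\cos2\vartheta\geq1$. Also $y\,b(iy_1)=O(\mu)$. Consider the disc
\[
\gamma(\zeta)=\Phi(\zeta)-iye+\bigl(iy_1-\zeta+y\,b(\zeta)-y\,b(iy_1)\bigr)e' .
\]
It satisfies $\gamma(iy_1)=p'$, and by \eqref{E:lin}
\[
\rho'\circ\gamma=\rho'\circ\Phi-\imag\zeta+y\imag b+y_1-y+O(\mu).
\]
On the segment $\imag\zeta=\mu$ we use $\rho'\circ\Phi>0$ and $\imag b\geq0$. On the arc we use $\rho'\circ\Phi\geq\imag\zeta-y-\mu$ and $\imag b\geq1$. In both cases
\[
\rho'\circ\gamma\geq y_1-y-C\mu .
\]
If the right-hand side were positive, $\gamma(\partial\Omega)$ would be a compact subset of $D'\subset\hat E'$. All small translates of $\gamma$ would then lie in $\hat E'$, and $p'$ would be an interior point of $\hat E'$. Hence $y_1\leq y+C\mu$.
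\end{proof}

\begin{prop}\label{P:normal}
The function $a=\partial_wg$ is H\"older continuous on $\bar D$ near $0$, and $a(0)\neq0$. The same holds for $\partial_{w'}(\rho\circ K)$ on $\bar D'$. Moreover, $g$ is comparable to $\rho$.
\end{prop}

\begin{proof}
We regard $a$, $\tau$ and $Tg=2\real(\tau a)$ as functions on $D'$ by means of $K$. Then $a=X\rho'$, where $X=(\partial_wH)\circ K$ is a holomorphic vector field on $D'$. By Lemma~\ref{L:hopf} and the Cauchy estimates,
\[
\nabla^lX=O(\rho'^{\,\lambda-1-l-}),\qquad a=O(\rho'^{\,0-}).
\]
Applying \eqref{E:interp} on balls of radius $c\rho'$, we get $\nabla a=O(\rho'^{\,-1-})$. Since $X$ is holomorphic, $\partial_{\bar w'}a=X(\partial_{\bar w'}\rho')$.

Take $\nu<\lambda$ as in Lemma~\ref{L:julia}. Let $\chi$ be a real cutoff function with small support, equal to $1$ near $0$, and put $B=\chi\tau a$ and $u=2\real B$. The estimates above and $K\in\Lambda^\lambda$ give
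\begin{equation}\label{E:dbarB}
|\partial_{\bar w'}B|\leq C\rho'^{\,\nu-1},\qquad|\Delta_{w'}u|\leq C\rho'^{\,\nu-2}.
\end{equation}
We claim that
\begin{equation}\label{E:u}
|u|\leq C\rho'^{\,\nu}.
\end{equation}

Fix $z'$ and work in the plane domain $\{w'\colon\rho'(z',w')>0\}$. On the support of $\chi$ we have $\Delta_{w'}\rho'^{\,\nu}\leq-c\rho'^{\,\nu-2}$. So for large $C$, independent of $z'$, the function
\[
v=\max(\pm u-C\rho'^{\,\nu},0)
\]
is subharmonic. Let $S$ be the closed set of those boundary points of the plane domain which are not interior points of $\hat E'$. By Lemma~\ref{L:julia}, we may choose $C$ so that $v=0$ on the vertical rays over $S$. Near any other boundary point $K$ is biholomorphic. Hence $g$ is smooth up to $M$ near the corresponding point, $Tg$ vanishes on $M$ there, and $v$ tends to $0$.

Removing the rays over $S$ leaves a union of vertical strips. Restrict $v$ to one of them and extend it by zero. The result has compact support and is subharmonic in the plane, except possibly at the two lower corners of the strip. We have $v\leq C\rho'^{\,-1/2}$. The sub-mean value property then gives $v=O(|w'-w_0'|^{-1/2})$ at a corner $w_0'$. Near the corner the strip lies in a sector of opening less than $\pi$, so $v$ is bounded there by the Phragm\'en--Lindel\"of principle. The maximum principle now gives $v=0$, which is \eqref{E:u}.

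By \eqref{E:dbarB}, \eqref{E:u} and the interior gradient estimate for Poisson's equation, $\partial_{w'}u=O(\rho'^{\,\nu-1})$. The same bound follows for $\partial_{w'}B=\partial_{w'}u-\overline{\partial_{\bar w'}B}$. Dividing by $\tau$, we find near $0$
\[
|\partial_{w'}a|+|\partial_{\bar w'}a|\leq C\rho'^{\,\nu-1},
\]
and hence $|a(Z'+iye)-a(Z')|\leq Cy^\nu$. To compare two points at distance $r$, translate both by $ir^{1/3}e$ and use $|\nabla a|\leq C\rho'^{\,-2}$. This shows that $a$ is H\"older continuous on $\bar D'$, and therefore on $\bar D$.

If $a(0)=0$, then $g(iye)=O(y^{1+c})$ for some $c>0$, which contradicts Lemma~\ref{L:hopf} for $K$. Finally, the boundedness of $a$ gives $g\leq C\rho$. The remaining assertions follow by symmetry.
\end{proof}

\section{Proof of Theorem~\ref{T:main}}\label{S:proof}

We keep the notation of section~\ref{S:normal}. By Proposition~\ref{P:normal}, condition (W) holds, and we know that $H,K\in\Lambda^\lambda$. In view of Corollary~\ref{C:smooth} and the symmetry between $H$ and $K$, it remains to prove (R) for $H$.

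We identify $D$ with $D'$ by means of $H$. Thus $Z$ and $Z'$ are two systems of holomorphic coordinates on the same domain, and $\rho$ and $\rho'$ are comparable functions on it. Derivatives such as $\partial_w$ refer to the first system, and derivatives such as $\partial_{w'}$ to the second. In particular $\partial_w=X$.

Choose smooth functions $\pi_j(Z)$ which equal $-\rho_{z_j}/\rho_w$ on $M$ and for which $\partial_{\bar w}\pi_j$ is flat on $M$. Put
\[
\omega=dw-\sum_j\pi_j\,dz_j,\qquad J=\omega(\partial_{w'}).
\]
In the coordinates $Z$, the coefficients of $\rho_w\omega-\partial\rho$ are $O(\rho)$. Hence $\rho_wJ=\partial_{w'}\rho+O(\rho^\lambda)$. By Proposition~\ref{P:normal}, $|J|$ is bounded above and below near $0$.

We say that a function has slow growth if it is $O(\rho^{-l})$ for some $l$. Define two algebras of functions on $D$ near $0$:
\begin{itemize}
\item $\Tm_0$ is generated by the holomorphic functions of slow growth, the derivatives $\partial_Z^\beta\pi_j$, and $1/J$;
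\item $\Tm$ is generated by $\Tm_0$, the antiholomorphic functions of slow growth, and the functions of $(Z,Z')$ which are smooth near $(0,0)$.
\end{itemize}
The algebra $\Tm$ is closed under all derivatives, in either system of coordinates, and $\Tm_0$ is closed under holomorphic derivatives. If $\Phi\in\Tm_0$, then every derivative of $\partial_{\bar w}\Phi$ is $O(\rho^l)$ for every $l$.

\begin{cl}\label{claim1}
Let $F\in\Tm$ and $F=O(\rho^{\mu-})$. If $\gamma\colon\mathbb D\to D$ is a holomorphic disc near $0$ on which $\sigma/2\leq\rho'\leq2\sigma$, then $\nabla(F\circ\gamma)(0)=O(\sigma^{\mu-})$, uniformly in $\gamma$.
\end{cl}

\begin{proof}
By \eqref{E:interp}, it is enough to find one exponent $m$ such that, for every $l$, the $C^l$ norm of $F\circ\gamma$ on $\frac12\mathbb D$ is $O(\sigma^{-m})$. This property is preserved under sums and products. It holds for all generators other than $1/J$ by the Cauchy estimates, and therefore for $J$. Since $J$ is bounded, \eqref{E:interp} improves the bound for each $C^l$ norm of $J\circ\gamma$ to $O(\sigma^{0-})$. Since $|J|$ is bounded below, the property follows for $1/J$.
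\end{proof}

In particular, each of $\partial_w$, $\partial_{\bar w}$ and $\partial_{w'}$ lowers the exponent $\mu$ by at most one. We next consider the vector fields
\[
\mathcal L_k=\partial_{z'_k}-\frac{\rho'_{z_k'}}{\rho'_{w'}}\,\partial_{w'},\qquad
Y_k=\partial_{z'_k}-\frac{\omega(\partial_{z_k'})}{J}\,\partial_{w'} .
\]
The first is smooth on the target and restricts to $\bar L_k'$ on $M'$. The second maps $\Tm_0$ into itself.

\begin{cl}\label{claim2}
Let $\Phi\in\Tm_0$, and let $\psi$ be a smooth function of $Z'$. If $\Phi-\psi=O(\rho^{1-})$, then $Y_k\Phi-\mathcal L_k\psi=O(\rho^{1/2-})$.
\end{cl}

\begin{proof}
At a point where $\rho'=\sigma$, the straight disc of radius $c\sigma^{1/2}$ in the direction $\mathcal L_k$, taken in the coordinates $Z'$, is admissible in Claim~\ref{claim1}. So $\mathcal L_k$ lowers exponents by at most $1/2$. Applying this to $\rho$ and to the functions $Z_j$, we get
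\[
\rho_w\,\omega(\mathcal L_k)=\mathcal L_k\rho+O(\rho\,|\mathcal L_kZ|)=O(\rho^{1/2-}).
\]
Hence
\[
Y_k=\mathcal L_k-J^{-1}\omega(\mathcal L_k)\,\partial_{w'}=\mathcal L_k+O(\rho^{1/2-})\,\partial_{w'} .
\]
It follows that both $Y_k(\Phi-\psi)$ and $(Y_k-\mathcal L_k)\psi$ are $O(\rho^{1/2-})$.
\end{proof}

Differentiation has cost half a power of $\rho$. The next claim restores it, and this is why the order of degeneracy plays no role.

\begin{cl}\label{claim3}
Let $\Phi\in\Tm_0$, and let $\psi$ be a smooth function of $Z'$. If $\Phi-\psi=O(\rho^{\mu-})$ for some $\mu>0$, then $\Phi-\psi=O(\rho^{1-})$.
\end{cl}

\begin{proof}
Let $\nu\leq\lambda$ be a H\"older exponent of $a=X\rho'$ in the coordinates $Z'$, as given by Proposition~\ref{P:normal}. It is enough to show that an exponent $\mu<1$ can be replaced by
\[
\mu_1=\min(1,\mu+\lambda\nu/2).
\]
Put $h=\Phi-\psi$ and $F=\partial_{\bar w}\psi=\bar X\psi\in\Tm$. Up to terms which vanish to infinite order on $M$, we have $F=-\partial_{\bar w}h$ and $\Delta_wh=-4XF$. By Claim~\ref{claim1}, $F=O(\rho^{\mu-1-})$.

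Fix a point $Z_0'$, and put $\sigma=\rho'(Z_0')$ and $y=\sigma^{\lambda/2}$. In the coordinates $Z'$, split
\[
X=X^y+V,\qquad X^y(Z')=X(Z'+iye).
\]
The coefficients of $\bar X$ are antiholomorphic, so $X^y$ differentiates only the smooth factors $\partial\psi/\partial\bar Z_j'$ in $F$. Therefore
\[
|X^yF(Z_0')|\leq C|X^y||X|\leq Cy^{-1}\sigma^{\lambda-1}\leq C\sigma^{-1}.
\]

On the shell $\sigma/2\leq\rho'\leq2\sigma$, the holomorphic vector field $V$ satisfies $|V|\leq C\sigma^{\lambda-1}$ and
\[
V\rho'(Z')=a(Z')-a(Z'+iye)+O(y|X^y|)=O(y^\nu).
\]
Its complex trajectory through $Z_0'$ therefore exists, and stays in the shell, for times $|\zeta|\leq c\sigma y^{-\nu}$. Indeed, in this time $\rho'$ changes by less than $\sigma/4$, and $Z'$ moves by at most $C\sigma^\lambda y^{-\nu}\leq C\sigma^{\lambda/2}$. Claim~\ref{claim1}, applied to this trajectory, gives
\[
VF(Z_0')=O\bigl(\sigma^{\mu-2+\lambda\nu/2-}\bigr).
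\]
Altogether, $\Delta_wh=O(\rho^{\mu_1-2-})$.

Let $0<\mu_2<\mu_1$, and let $\chi$ be a cutoff function with small support, equal to $1$ near $0$. Since $\partial_wh$ and $\partial_{\bar w}h$ are $O(\rho^{\mu-1-})$, we have $|\Delta_w(\chi h)|\leq C\rho^{\mu_2-2}$. Also, $\chi h$ tends to $0$ at $M$. On the support of $\chi$ we have $\Delta_w\rho^{\mu_2}\leq-c\rho^{\mu_2-2}$, because $\mu_2<1$. The maximum principle on the lines $z=\mathrm{const}$ yields $|\chi h|\leq C\rho^{\mu_2}$.
\end{proof}

We can now prove (R). Put
\[
\Phi_\alpha=Y^\alpha w'\in\Tm_0,\qquad\psi_\alpha=\mathcal L^\alpha w' ,
\]
with the factors in the same order in both products. Then $\Phi_0=\psi_0$. Claims~\ref{claim2} and~\ref{claim3}, used alternately, give
\[
\Phi_\alpha-\psi_\alpha=O(\rho^{1-})\qquad\text{for every }\alpha .
\]
So $\Phi_\alpha$ is continuous up to $M$, with boundary value $\psi_\alpha\circ H=\overline{\phi'_\alpha\circ H}$. Its derivatives have slow growth, and all derivatives of $\partial_{\bar w}\Phi_\alpha$ vanish to infinite order on $M$. Hence $\Phi_\alpha\circ\Psi\in\A^+$, and $\phi_\alpha'\circ H\in\A^-$.

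This is (R) for $H$, and the same argument gives (R) for $K$. By Corollary~\ref{C:smooth}, for every $j$ both maps are of class $C^j$ near $0$. Since $0$ was an arbitrary point of $M$, Theorem~\ref{T:main} follows. \qed

\begin{thebibliography}{99}
\bibitem{BV} G.~P. Balakumar and K.~Verma, \emph{Some regularity theorems for CR mappings}, Math. Z. \textbf{274} (2013), 117--144.
\bibitem{BER} M.~S. Baouendi, P.~Ebenfelt and L.~P. Rothschild, \emph{Real submanifolds in complex space and their mappings}, Princeton University Press, 1999.
\bibitem{BJT} M.~S. Baouendi, H.~Jacobowitz and F.~Treves, \emph{On the analyticity of CR mappings}, Ann. of Math. \textbf{122} (1985), 365--400.
\bibitem{BT} M.~S. Baouendi and F.~Treves, \emph{A property of the functions and distributions annihilated by a locally integrable system of complex vector fields}, Ann. of Math. \textbf{113} (1981), 387--421.
\bibitem{Be} S.~Bell, \emph{Local regularity of CR homeomorphisms}, Duke Math. J. \textbf{57} (1988), 295--300.
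\bibitem{BC} S.~Bell and D.~Catlin, \emph{Regularity of CR mappings}, Math. Z. \textbf{199} (1988), 357--368.
\bibitem{BX} S.~Berhanu and M.~Xiao, \emph{On the $C^\infty$ version of the reflection principle for mappings between CR manifolds}, Amer. J. Math. \textbf{137} (2015), 1365--1400.
\bibitem{BM} E.~Bierstone and P.~D. Milman, \emph{Semianalytic and subanalytic sets}, Publ. Math. IH\'ES \textbf{67} (1988), 5--42.
\bibitem{DA} J.~P. D'Angelo, \emph{The notion of formal essential finiteness for smooth real hypersurfaces}, Indiana Univ. Math. J. \textbf{36} (1987), 897--903.
\bibitem{DP} K.~Diederich and S.~Pinchuk, \emph{Regularity of continuous CR maps in arbitrary dimension}, Michigan Math. J. \textbf{51} (2003), 111--140.
\bibitem{Fe} C.~Fefferman, \emph{The Bergman kernel and biholomorphic mappings of pseudoconvex domains}, Invent. Math. \textbf{26} (1974), 1--65.
\bibitem{La} B.~Lamel, \emph{A $C^\infty$-regularity theorem for nondegenerate CR mappings}, Monatsh. Math. \textbf{142} (2004), 315--326; arXiv:math/0012010.
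\bibitem{LM} B.~Lamel and N.~Mir, \emph{On the $C^\infty$ regularity of CR mappings of positive codimension}, Adv. Math. \textbf{335} (2018), 696--734.
\bibitem{Me} J.~Merker, \emph{On envelopes of holomorphy of domains covered by Levi-flat hats and the reflection principle}, Ann. Inst. Fourier \textbf{52} (2002), 1443--1524.
\bibitem{NWY} L.~Nirenberg, S.~Webster and P.~Yang, \emph{Local boundary regularity of holomorphic mappings}, Comm. Pure Appl. Math. \textbf{33} (1980), 305--338.
\bibitem{PK} S.~I. Pinchuk and S.~V. Khasanov, \emph{Asymptotically holomorphic functions and their applications}, Mat. Sb. \textbf{134} (1987), 546--555.
\bibitem{PSS} S.~Pinchuk, R.~Shafikov and A.~Sukhov, \emph{Some aspects of holomorphic mappings: a survey}, arXiv:1703.07243.
\bibitem{Ro} J.-P. Rosay, \emph{\`A propos de ``wedges'' et d'``edges'', et de prolongements holomorphes}, Trans. Amer. Math. Soc. \textbf{297} (1986), 63--72.
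\bibitem{Tr} J.-M. Tr\'epreau, \emph{Sur le prolongement holomorphe des fonctions C-R d\'efinies sur une hypersurface r\'eelle de classe $C^2$ dans $\C^n$}, Invent. Math. \textbf{83} (1986), 583--592.
\bibitem{Tu1} A.~E. Tumanov, \emph{Extension of CR-functions into a wedge from a manifold of finite type}, Mat. Sb. \textbf{136} (1988), 128--139.
\bibitem{Tu2} A.~Tumanov, \emph{Extremal discs and the regularity of CR mappings in higher codimension}, Amer. J. Math. \textbf{123} (2001), 445--473.
\end{thebibliography}
\end{document}
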